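\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\stat}[1]{\par\medskip\noindent{\bf #1}\quad}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\par\smallskip}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof}\quad}
\newcommand{\done}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title{\bf Classification of the translation invariant phases for the stochastic quantization of $\Phi^4_2$ and $\Phi^4_3$ and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}

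We determine all translation invariant stationary laws of the $\Phi^4$ stochastic quantization equation on $\R^2$ and on $\R^3$, for every coupling constant and every mass. They are the convex combinations of two measures $\nu^+$ and $\nu^-$. Hence either the invariant measure is unique, or there are exactly two translation invariant pure phases. As applications, the periodic $\Phi^4$ measures and the law of the solution started from zero both converge to $\frac12(\nu^++\nu^-)$, this limit is continuous in the mass, and $\nu^\pm$ satisfy the Osterwalder--Schrader axioms, including rotation invariance and clustering.

\smallskip
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H17, 81T08, 82B26, 82C28}

\noindent{\footnotesize{\bf Keywords}: stochastic quantization, invariant measures, pure phases, random currents, relative entropy}

\section{Introduction}

Let $d\in\{2,3\}$, $\lambda>0$ and $\mu\in\R$. We study the long time behaviour of the stochastic quantization equation on $\R^d$,
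\begin{equation}\label{spde}
dX=(\Delta X-\mu X-\lambda X^3+\infty\cdot X)\,dt+\sqrt2\,dW .
\end{equation}
Here $W$ is a cylindrical Wiener process on $L^2(\R^d)$, and $\infty\cdot X$ stands for the mass counterterm, which is specified in Section 2.

Parisi and Wu [PW81] proposed to obtain the states of a Euclidean field theory as the limit laws of such an equation. This raises two questions: whether the equation defines a unique dynamics, and which laws the dynamics converges to.

The first question has been studied in depth. For $d=2$, solutions were constructed by Dirichlet forms in [AR91] and pathwise in [DD03, MW17]. R\"ockner, Zhu and Zhu [RZZ17] identified the two constructions, deduced restricted Markov uniqueness, and showed that the infinite volume $P(\Phi)_2$ field is invariant. See [Nag26] for recent progress on uniqueness of the generator. For $d=3$ the local theory is due to Hairer [Hai14], and the Markov process on $\R^3$ was constructed in [DHYZ25].

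For the second question, answers are known at high temperature, that is, for large $\mu$. The invariant measure is unique for $d=2$ throughout the phase of finite susceptibility [BDW25], and for $d=3$ at small coupling [DHYZ25]. For very negative $\mu$ the symmetry $\phi\mapsto-\phi$ is broken [GJS75, FSS76, CGW22]. Two invariant measures of opposite magnetisation are then expected [RZZ17b, BDW25]. The cited results do not exclude further phases.

The corresponding problem for the Ising model has a long history. Lebowitz [Leb77] showed that there are at most two translation invariant pure phases, outside a countable set of temperatures. The exceptional set was removed by Bodineau [Bod06], by Aizenman, Duminil-Copin and Sidoravicius [ADS15], and in general by Raoufi [Rao20]. The lattice $\phi^4$ model was treated in [GPPS22]. These proofs modify configurations edge by edge, at a cost that degenerates in the continuum limit. They also use the DLR equations, which are not available for the invariant measures of (\ref{spde}) when $d=3$.

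In this paper we solve the problem for the continuum models. For all $\lambda>0$ and $\mu\in\R$ we construct a measure $\nu^+$ with magnetisation $m^*\geq0$. With $\nu^-$ its image under $\phi\mapsto-\phi$, we prove (Theorem 4.2) that
\begin{equation}\label{main}
\{\text{translation invariant stationary laws of (\ref{spde})}\}=\{p\nu^++(1-p)\nu^-:0\le p\le1\}.
\end{equation}
The law of the solution approaches this segment from every translation invariant initial law. If $m^*=0$ there is only one invariant measure. To our knowledge, a classification valid at all temperatures was not known in either dimension.

It follows that the periodic $\Phi^4_d$ measures converge, without passing to a subsequence, to $\frac12(\nu^++\nu^-)$. This limit is continuous in $\mu$, and $\nu^\pm$ are Euclidean invariant and clustering (Corollary 4.3). For the periodic approximation of $\Phi^4_3$, rotation invariance was left open in [GH21] and proved at small coupling in [DHYZ25]. Constructions with other boundary conditions are in [FO76, SS76].

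We do not classify invariant measures without translation invariance when $m^*>0$. Nor do we decide whether $m^*$ vanishes at the transition point; (\ref{main}) holds there in either case.

The proof is carried out on the lattice, uniformly in the mesh, and has three parts.
\begin{itemize}
\item We cut the torus into large boxes by walls of high mass, and show that the field in a box has the full amplitude $m^*$ (Theorem 3.9). Otherwise four distinct random current clusters would often come close to each other, which a counting argument forbids. The counting is that of Burton and Keane [BK89], and the comparison of an ordered and a free current follows [ADS15, Rao20]. Their finite energy property is replaced by a Harnack type inequality which survives the continuum limit (Lemma 3.4).
\item By monotonicity of the random cluster representation, every law with vanishing relative entropy per unit volume has amplitude $m^*$ as well (Theorem 3.10).
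\item The dynamics drives the relative entropy per unit volume to zero from any initial law (Theorem 3.11). The use of this quantity goes back to Holley [Hol71]. Our proof combines the log-Sobolev criterion of Bauerschmidt and Dagallier [BD24] with conditioning on a noisy observation, as in stochastic localisation [CE22].
\end{itemize}

Section 2 states the results taken from the literature. Section 3 contains the finite volume estimates. In Section 4 we pass to infinite volume and prove the main theorem and its applications.

\section{Preliminary}

Let $\Lambda=(\eps\mathbb Z/L\mathbb Z)^d$ and $V=L^d$. The lengths $\eps,L,r,R$ are powers of $2$. The mesh $\eps$ is small, and $L$ is large compared with all other lengths. Constants $c,C>0$ depend only on $d,\lambda,\mu$ and on their subscripts, and never on $\eps$ or $L$.

We write $\int f=\eps^d\sum_xf(x)$ and $\overline f=V^{-1}\int f$. The average over $B$ is $\av_B$, and $|x|$ is the supremum distance to $0$. Lattice fields are identified with periodic piecewise constant functions. We set $\Phi_B=\av_B\phi$, $B_r(x)=x+[0,r)^d$ and $\Phi_r(x)=\Phi_{B_r(x)}$.

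The kernel $\Gamma\ge0$ of $(1-\Delta_\eps)^{-1}$ satisfies $\int\Gamma(0,\cdot)=1$ and $\int\Gamma(0,\cdot)^2\le C$. It is bounded at distances $\geq1/2$, and tends to infinity as $\eps$ and the distance tend to $0$. The counterterm is $a_\eps=-3\lambda\Gamma(0,0)+6\lambda^2\int\Gamma(0,\cdot)^3$, evaluated at $L=\infty$. The conventions in our references differ from this by rescalings and bounded shifts of $\mu$.

For $k:\Lambda\to[0,\infty)$ and $h:\Lambda\to\R$ define
$$\nu_{k,h}(d\phi)\propto\exp\Big(-\int\Big[\tfrac12|\nabla_\eps\phi|^2+\tfrac12(\mu+a_\eps+k)\phi^2+\tfrac\lambda4\phi^4-h\phi\Big]\Big)d\phi,\qquad \nu=\nu_{0,0}.$$
Expectations are denoted by $\la\cdot\ra_{k,h}$ and covariances by $\la\cdot\,;\cdot\ra_{k,h}$. Unless stated otherwise, $h\ge0$ is constant. Put
$$G_k(x,y)=\la\phi_x\phi_y\ra_{k,0},\quad G=G_0,\quad \chi(k)=\max_x\int G_k(x,y)dy,\quad M(h)=\la\phi_0\ra_{0,h}.$$

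\head{The dynamics}

The lattice equation is
\begin{equation}\label{sde}
dX=(\Delta_\eps X-(\mu+a_\eps)X-\lambda X^3)\,dt+\sqrt2\,dW .
\end{equation}
It is reversible for $\nu$ and preserves the pointwise order of initial data. Let $H(\rho|\nu)$ be the relative entropy and $I(\rho|\nu)=\int\|\nabla\log\frac{d\rho}{d\nu}\|_{L^2(\Lambda)}^2d\rho$. The law $\rho_t$ of $X_t$ has finite entropy for $t>0$, and $\frac d{dt}H(\rho_t|\nu)=-I(\rho_t|\nu)$.

Let $E$ be the weighted H\"older--Besov space $\mathcal C^\alpha(w)$, with $\alpha$ slightly smaller than $1-d/2$ and $w$ a slowly decaying polynomial weight.

\stat{Theorem 2.1} (i) Equation (\ref{spde}) defines a Feller semigroup $P_t$ on $E$ which commutes with Euclidean motions and with $\phi\mapsto-\phi$. On the torus of side $L$ it has a unique invariant measure $\nu^L$.

(ii) There is a space $E'=\mathcal C^{\alpha'}(w')$, $\alpha'>\alpha$, compactly embedded in $E$, such that all moments of $\|X_t\|_{E'}$ are bounded uniformly in $t\geq1$, in the initial condition and in $L\le\infty$.

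(iii) If $L$-periodic initial data converge in $E$ as $L\to\infty$, then the periodic solutions at time $t$ converge in law to the solution on $\R^d$.

(iv) Fix $L$ and let $\eps\to0$. If the initial data of (\ref{sde}) converge in $\mathcal C^\alpha$, then the solutions at time $t$ converge in law to the periodic solution of (\ref{spde}). Moreover, $\nu$ converges weakly to $\nu^L$ in $\mathcal C^\alpha$.

\medskip
For (i)--(iii) see [MW17] and [BDW25, Section 2] if $d=2$, and [MoW20] and [DHYZ25, Section 2] if $d=3$. For (iv) see [HM18, ZZ18], whose argument simplifies for $d=2$. The tightness of $\nu$ used there holds for all $\mu$, by Lemma 3.1(ii) below and the Gaussian moment inequality.

Let $Z$ be the stationary solution of $dZ=(\Delta_\eps-1)Zdt+\sqrt2dW$.

\stat{Lemma 2.2} Every solution of (\ref{sde}) satisfies $\E\int(X_t-Z_t)^2\le CV$ for $t\geq1$.

\medskip
For $d=3$ this comes from the energy estimate [GH21, Theorem 4.5], together with the remark there on negative masses. One writes $X=Z+Y+v$, where $Y$ is built from the noise and has bounded local moments. For a polynomial weight $\varrho$ and $t\le1$, the estimate gives
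$$\partial_t\|\varrho^2v\|_{L^2}^2+c\|\varrho v\|_{L^4}^4\le(1+|\log t|)^C\,\Xi,$$
where $\Xi$ depends only on the noise and has bounded moments. It is applied in [GH21] to the stationary solution, but it is a pathwise inequality which holds for any initial data. The quartic term bounds $\|\varrho^2v_1\|_{L^2}$ independently of $v_0$. Averaging over translates of $\varrho$ and restarting at time $t-1$ gives the lemma. For $d=2$ one takes $Y=0$ and uses the $L^2$ energy estimate of [MW17], whose proof is the same on the lattice.

\head{Correlation inequalities}

We use the following classical facts [SG73, FFS92].
\begin{itemize}
\item Griffiths: monomials in $\phi$ have nonnegative means and covariances. Their means therefore decrease in $k$ and increase in $h\geq0$.
\item FKG: increasing functions of $\phi$ are positively correlated.
\item GHS: third cumulants are nonpositive. Hence $\la\phi_x;\phi_y\ra_{k,h}\le G_k(x,y)$.
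\item Lebowitz: fourth cumulants are nonpositive when $h=0$.
\item The infrared bound [FSS76]: $0\le\hat G(p)\le1/\omega(p)$, where $\omega$ is the symbol of $-\Delta_\eps$.
\end{itemize}

For $s>0$ let $\Psi_k(s)=s^{-1}\exp\int_s^\infty(\chi(k+u)-u^{-1})du$.

\stat{Theorem 2.3} ([BD24]) (i) There are $K\geq1$ and an integrable function $p\geq0$ on $[K,\infty)$, independent of $\eps$ and $L$, such that $\chi(s)\le s^{-1}+p(s)$ for $s\geq K$. Moreover, $\|G_K-\Gamma\|_\infty\le C$.

(ii) For all $k\geq0$ and all $y:\Lambda\to\R$,
$$H(\rho|\nu_{k,y})\le c(k)\,I(\rho|\nu_{k,y}),\qquad c(k)=\frac12\int_0^\infty\Psi_k(s)^2ds.$$

Part (i) is [BD24, Proposition 4.1] and the $L^\infty$ estimate in its proof, which extend [BFS83]. Part (ii) is [BD24, Theorem 2.1] with $t=1/s$. It is stated there for $y=0$. Its proof rests on a covariance bound which holds for every external field, and so applies to all $y$.

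We fix this $K$. Inserting (i) into (ii) gives
\begin{equation}\label{lsi}
c(S)\le C/S\ \text{ for constants }S\geq K,\qquad c(k)\le Ce^{2K\chi(k)}\ \text{ for all }k\geq0.
\end{equation}

\head{Random walk representation}

\stat{Lemma 2.4} For $k,b\geq0$,
\begin{align}
G_k(x,y)&\le G_{k+b}(x,y)+\int G_{k+b}(x,v)b(v)G_k(v,y)dv,\label{res}\\
G_{k+b}(x,y)&\geq G_k(x,y)\exp\Big(-\frac1{G_k(x,y)}\int G_k(x,v)b(v)G_k(v,y)dv\Big).\label{jen}
\end{align}

\pf Let $\zeta$ be the random walk with generator $\Delta_\eps$ and $\tau_T$ its occupation density up to time $T$. By [BFS82],
$$G_k(x,y)=\eps^{-d}\int_0^\infty\E_x[1_{\zeta_T=y}\,z_k(\tau_T)]dT,\qquad z_k(\tau)=\big\la e^{-\int[(\mu+a_\eps+k)\tau+\lambda\tau^2+\lambda\tau\phi^2]}\big\ra_{k,0}.$$
We have $z_k(\tau+\tau')=z_k(\tau)z_{k+2\lambda\tau}(\tau')$, and $z_{k+b}(\tau)\geq e^{-\int b\tau}z_k(\tau)$ by Griffiths' inequality. Insert
$$1=e^{-\int b\tau_T}+\int_0^Tb(\zeta_s)e^{-\int b\tau_s}ds,$$
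split the walk at time $s$, and use $G_{k+2\lambda\tau_s}\le G_k$. This gives (\ref{res}). The same splitting shows that the walk measure gives $\int b\tau_T$ an integral of at most $\int G_k(x,v)b(v)G_k(v,y)dv$. Jensen's inequality then gives (\ref{jen}).\done

\section{Finite volume case}

\subsection{Estimates for correlation functions}

\stat{Lemma 3.1} (i) $M(2)\le C$.

(ii) $\|G-\Gamma\|_\infty\le C$.

(iii) $\la e^{|\phi(f)|}\ra_{k,h}\le2\exp\big(\|f\|_{L^1}M(h+\|f\|_\infty)\big)$, where $\phi(f)=\int f\phi$.

(iv) There is $\delta>0$ such that $\int G_K(0,x)e^{\delta|x|}dx\le C$.

\pf (i) Start (\ref{sde}) from $\nu_{0,2}$, whose entropy is at most $2M(2)V$. Integration by parts gives $|\frac d{dt}\E\overline{X_t}|^2\le I(\rho_t|\nu)/V$. Hence $M(2)\le\E\overline{X_1}+\sqrt{2M(2)}$, and $\E\overline{X_1}\le C$ by Lemma 2.2.

(ii) Lemma 2.2 for the stationary solution gives $V^{-1}\sum_{|p|\le1}\hat G(p)\le C$. For $|p|>1$ the infrared bound gives $\hat G-\hat\Gamma\le\omega^{-2}$. Thus $V^{-1}\sum_p(\hat G-\hat\Gamma)_+\le C$. On the other hand,
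$$V^{-1}\sum_p(\hat G-\hat\Gamma)\geq G_K(0,0)-\Gamma(0,0)\geq-C.$$
So $V^{-1}\sum_p|\hat G-\hat\Gamma|\le C$.

(iii) By Griffiths' inequality, $\la e^{\pm\phi(f)}\ra\le\la e^{\phi(|f|)}\ra$. For $s\le1$ the derivative of $\log\la e^{s\phi(|f|)}\ra$ is at most $\|f\|_{L^1}M(h+\|f\|_\infty)$.

(iv) Let $w(x)=\cosh(\delta|x_1|)$, $D(s)=\int G_s(0,x)(w(x)-1)dx$ and $\Psi=\Psi_0$. By (\ref{res}), $-\partial_sG_s\le G_s*G_s$. Since $G_s$ is even and $w(x+y)+w(x-y)\le2w(x)w(y)$, we obtain $-D'\le2\chi D+D^2$. As $\Psi'=-\chi\Psi$, this says $(\Psi^2/D)'\le\Psi^2$.

For large $s$ the random walk representation gives $G_s\le(-\Delta_\eps+\mu+a_\eps+s)^{-1}$. Hence $\limsup_{s\to\infty}s^2D(s)\le2\delta^2$, while $s\Psi(s)\to1$. Therefore
$$\Psi(K)^2/D(K)\geq(2\delta^2)^{-1}-\int_K^\infty\Psi^2ds .$$
By Theorem 2.3(i), $\Psi(s)\le C/s$ for $s\geq K$. So $D(K)\le C$ for small $\delta$. The other coordinates are treated in the same way.\done

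By (i) and (iii), all moments of $\Phi_r$, $r\geq1$, are bounded uniformly in $r$, $k$ and $h\le1$. The next inequality will be used to move a point of a correlation function.

\stat{Lemma 3.2} Let $P=1$ or $P=\phi_y$. For every cube $B$ and every $z$,
\begin{equation}\label{cs}
\Big(\av_{w\in B}G_k(z,w)\la\phi_wP\ra_{k,h}\Big)^2\le\la\phi_zP\ra_{k,h}\av_{w,w'\in B}\la\phi_zP\phi_w\phi_{w'}\ra_{k,h}\,G_k(w,w').
\end{equation}

\pf We use Ginibre's duplicate variables. Take independent $\phi\sim\nu_{k,h}$ and $\phi'\sim\nu_{k,0}$, and write $\phi=t+q$, $\phi'=t-q$. Let $\mathcal G$ be generated by $|t|$ and $|q|$. Given $\mathcal G$, the signs of $t$ and of $q$ are independent ferromagnetic Ising models with nonnegative fields. So all monomials in $t,q$ have nonnegative conditional expectation, and $|\E[\phi_z'P|\mathcal G]|\le\E[\phi_zP|\mathcal G]$.

The variable $F=\av_B\phi\phi'=\av_B(t^2-q^2)$ is $\mathcal G$-measurable. By the Cauchy--Schwarz inequality,
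$$\E[\phi_z'PF]^2\le\E[\phi_zP]\,\E[\phi_zPF^2],$$
which is (\ref{cs}).\done

\stat{Lemma 3.3} $G_K(z,y)\geq c_r$ for $|z-y|\le r$.

\pf By Theorem 2.3(i), $G_K\geq1$ up to some distance $\ell_0>0$, and we may assume $\eps\ll\ell_0$. Suppose that $G_K\geq c$ up to distance $\ell\geq\ell_0$, and let $|z-y|\le3\ell/2$. Choose a cube $B$ with side of order $\ell$ all of whose points are within distance $\ell$ of both $z$ and $y$. Apply (\ref{cs}) with $P=\phi_y$, $k=K$, $h=0$. Lebowitz' inequality and Lemma 3.1(ii) give
$$c^4\le C_\ell\,G_K(z,y)\big(G_K(z,y)+1\big).$$
The claim follows by iteration.\done

From now on $\psi_r$ denotes a convex increasing function on $[0,\infty)$ which vanishes only at $0$. It depends only on $r,d,\lambda,\mu$ and may change from line to line.

\stat{Lemma 3.4} Let $B$ be a cube of side $r\geq1$, and let $z\in B$, $0\le k\le K$, $0\le h\le1$. For $b\geq0$ let $u_b(w)$ denote either $\la\phi_w\ra_{k+b,h}$, or $G_{k+b}(y,w)$ with $y$ at distance at least $1$ from $B$. Let $\alpha$ be a measure on the functions $b\geq0$ such that
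\begin{equation}\label{alpha}
\int\Big(1+\int G_K(z,v)b(v)dv\Big)\alpha(db)\le C.
\end{equation}
Then
$$\int u_b(z)\,\alpha(db)\geq\psi_r\Big(\int\av_Bu_b\ \alpha(db)\Big).$$

\pf Let $a>0$ be a lower bound for the argument of $\psi_r$. Consider the product of $\alpha$ with the uniform law of $w\in B$. Since $u_b\le C$ on $B$, the set $\{u_b(w)\geq ca\}$ has measure at least $ca$. By (\ref{alpha}), the function
$$e(b,w)=\int G_K(z,v)b(v)G_K(v,w)dv$$
has integral at most $C$. So both $u_b(w)\geq ca$ and $e(b,w)\le C/a$ hold on a set of measure at least $ca/2$. On this set, (\ref{jen}) and Lemma 3.3 give
$$G_{k+b}(z,w)\geq G_{K+b}(z,w)\geq c_re^{-C_r/a}.$$
Hence $\int\av_{w\in B}G_{k+b}(z,w)u_b(w)\,\alpha(db)\geq c_{r,a}$.

Now apply (\ref{cs}) with mass $k+b$. The last average in (\ref{cs}) is at most $C_r$, by Lemma 3.1 and the GHS or the Lebowitz inequality. Thus $\int u_b(z)^{1/2}\alpha(db)\geq c_{r,a}$, and therefore $\int u_b(z)\alpha(db)\geq c_{r,a}$. Since $a$ ranges over a bounded interval, this lower bound has a convex minorant of the required kind.\done

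We now introduce the walls. Let $k_R(x)=K$ if some coordinate of $x$ is within $\sqrt R$ of $R\mathbb Z$, and $k_R(x)=0$ otherwise. Then $\overline{k_R}\le C/\sqrt R$.

\stat{Lemma 3.5} For $R$ large, $\max_x\int G_{k_R}(x,y)e^{|x-y|/R}dy\le C_R$. In particular, $c(k_R)\le C_R$.

\pf The set $\{k_R=0\}$ is a union of cubes at mutual distance at least $\sqrt R$. Let $U$ be one of them, $U'$ the union of the others, and $k=K1_{U^c}$. For $x\in U$, (\ref{res}) and symmetry give
$$G_k(x,v)\le G_K(x,v)+K\int_UG(x,z)G_K(z,v)dz.$$
By Lemma 3.1(ii) and (iv), the integral of $G_k(x,v)e^{|x-v|/R}$ over $v\in\Lambda$ is at most $CR^d$. Its integral over $U'$ is at most $CR^de^{-\delta\sqrt R/2}\le1/(2K)$. Again by (\ref{res}),
$$G_{k_R}(x,y)\le G_k(x,y)+K\int_{U'}G_k(x,v)G_{k_R}(v,y)dv.$$
So the maximum $m$ of the required integral over $x\in\{k_R=0\}$ satisfies $m\le CR^d+m/2$. For the remaining $x$, apply (\ref{res}) with $b=K-k_R$. The last claim follows from (\ref{lsi}).\done

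\subsection{Random currents}

In this subsection $\Lambda$, $0\le k\le K$ and $0\le h\le1$ are fixed. Following [SG73], we replace each $x\in\Lambda$ by a block of $N$ Ising spins. Let $\kappa=(3\lambda\eps^d)^{-1/4}$ and $\gamma=\kappa N^{1/4}$. Two spins in the block $x$ have coupling
$$N^{-1}\big(1-N^{-1/2}\kappa^2\eps^d(\mu+a_\eps+2d\eps^{-2}+k(x))\big).$$
Spins in neighbouring blocks have coupling $\eps^{d-2}\kappa^2N^{-3/2}$. The field is $h_N=\eps^dh\kappa N^{-3/4}$. We denote the couplings by $J_e$.

Deleting a set $S$ of spins amounts to increasing the mass by
$$b_S(x)=|S\cap\text{block }x|/(\gamma^2\eps^d).$$
More precisely, suppose that $b_{S_N}\to b$ as $N\to\infty$, and that $v_1,\dots,v_n\notin S_N$ are distinct sites in the blocks $x_1,\dots,x_n$. Then, by [SG73] and exchangeability within blocks,
\begin{equation}\label{gs}
\gamma^n\la\sigma_{v_1}\cdots\sigma_{v_n}\ra_{S_N^c}\to\la\phi_{x_1}\cdots\phi_{x_n}\ra_{k+b,h}.
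\end{equation}

A current $\mathbf n$ assigns nonnegative integers to edges and to sites. Its weight is $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!\,\prod_vh_N^{\mathbf n_v}/\mathbf n_v!$. Its sources are the sites $v$ for which $\mathbf n_v+\sum_{e\ni v}\mathbf n_e$ is odd.

We consider pairs $(\mathbf n,\mathbf n')$, where $\mathbf n$ has source set $\mathcal A$, and $\mathbf n'$ is a sourceless current for the model with zero field. Let $\Q^{\mathcal A}$ be the product of their weights, normalised so that $\Q^\emptyset$ is a probability measure. Clusters are the components of $\{e:\mathbf n_e+\mathbf n'_e>0\}$. Let $\mathcal F_{\mathcal A'}$ be the event that every cluster contains an even number of points of $\mathcal A'$. The switching lemma [Aiz82, ADS15, Rao20] states that
\begin{equation}\label{sw}
\Q^{\mathcal A}(\mathcal F_{\mathcal A'})=\la\sigma_{\mathcal A\triangle\mathcal A'}\ra_h\,\la\sigma_{\mathcal A'}\ra_0 .
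\end{equation}
If $S$ is the union of the clusters of some given sites, then the weights factorise over $S$ and $S^c$. In particular, sources outside $S$ contribute their spin correlation in the model on $S^c$.

For a partition $\mathcal P$ of $\{1,\dots,n\}$, choose distinct sites $v_i$ in the blocks $x_i$ and put
$$Q(\mathcal P;x_1,\dots,x_n)=\lim_N\gamma^n\Q^{\{v_1,\dots,v_n\}}(\text{the clusters induce }\mathcal P).$$
The limits are taken along a subsequence for which they all exist. Let $A(x_1,\dots,x_4)$ be this weight for the partition into four singletons. Let $A_r(x)$ be its average over $B_r(x)^4$.

\stat{Lemma 3.6} $\psi_r(\overline{A_r})\le Ch$.

\pf {\it Step 1.} We show that
\begin{equation}\label{four}
\lambda\int A(x,x,x,x)dx\le4h\int\la\phi_x\ra_{k,h}dx .
\end{equation}
Call a site $o$ a junction if the following conditions hold:
\begin{itemize}
\item $\mathbf n_o=0$, and $\mathbf n'$ vanishes on all edges at $o$;
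\item $\mathbf n$ equals $1$ on four edges joining $o$ to sites of its own block, and $0$ on the other edges at $o$;
\item these four sites lie in different clusters once $o$ is removed.
\end{itemize}
Under $\Q^\emptyset$, by parity, each of the four clusters contains a site $v$ with $\mathbf n_v>0$. In each cluster of $\mathbf n+\mathbf n'$ choose a minimal tree containing all such sites. Its leaves are sites with $\mathbf n_v>0$, and every junction has degree four in one of these trees. Hence there are at most $\frac12\sum_v\mathbf n_v$ junctions. Moreover,
$$\Q^\emptyset\Big[\sum_v\mathbf n_v\Big]=h_N\sum_v\la\sigma_v\ra_h\to h\int\la\phi_x\ra_{k,h}dx.$$

Let $o$ be in the block $x$. Removing its four edges shows that
$$\Q^\emptyset(o\text{ is a junction})=\Big(\frac1{24}+o(1)\Big)\Q^{\{v_1,\dots,v_4\}}(\text{four different clusters, no current at }o),$$
with $v_1,\dots,v_4$ in the block $x$. The condition at $o$ costs only $o(\gamma^{-4})$. Indeed, deleting $o$ does not change the limit (\ref{gs}), and it divides each normalising constant by $\la\cosh(h_N+\sum_wJ_{ow}\sigma_w)\ra_{\{o\}^c}\to1$. Since $N/\gamma^4=3\lambda\eps^d$, the expected number of junctions tends to $\frac\lambda8\int A(x,x,x,x)dx$. This proves (\ref{four}).

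{\it Step 2.} Fix $x_2,x_3,x_4$. Restrict $\gamma^3\Q^{\{v_2,v_3,v_4\}}$ to the event that the three sources lie in different clusters. Let $S$ be the union of these clusters, and let $\alpha_N$ be the image measure of $b_S$.

Put $\bar m=\max_v\la\sigma_v\ra_h$, so that $\gamma\bar m\le C$ for large $N$. We condition on the clusters one at a time and use Griffiths' inequality. This shows that the total mass is at most $(\gamma\bar m)^3$. Conditioning on two of the clusters and applying (\ref{sw}) in their complement, we find that the event $w\in S$ has mass at most $(\gamma\bar m)^3\sum_{i\geq2}\la\sigma_{v_i}\sigma_w\ra_0$.

So $\alpha_N$ is tight, and a limit point $\alpha$ satisfies
$$\int\alpha(db)\le C,\qquad\int b(v)\,\alpha(db)\le C\sum_{i\geq2}G(x_i,v).$$
By Lemma 3.1, (\ref{alpha}) holds for every $z$. Now add a fourth source, and average its position over the block $x_1$. Factorisation and (\ref{gs}) give
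$$A(x_1,\dots,x_4)=\int\la\phi_{x_1}\ra_{k+b,h}\,\alpha(db).$$
Lemma 3.4 therefore yields
$$A(x,x_2,x_3,x_4)\geq\psi_r\Big(\av_{x_1\in B_r(x)}A(x_1,\dots,x_4)\Big).$$
Since $A$ is symmetric, we may apply this to each of the four points. Jensen's inequality gives $A(x,x,x,x)\geq\psi_r(A_r(x))$. We conclude by (\ref{four}).\done

\stat{Lemma 3.7} Let $B,B'$ be cubes of side $r\geq1$ at distance at least $1$. Then
$$\big\la\Phi_B^2\,;\av_{B'}\phi^2\big\ra_{k,0}\geq\psi_r\big(\la\Phi_B^2;\Phi_{B'}^2\ra_{k,0}\big).$$

\pf Take $h=0$. Let $q(y,w;x,z)$ be the weight $Q$ of the partition $\{y,w\},\{x,z\}$. Each cluster now contains an even number of sources. So (\ref{sw}) gives
$$\la\phi_x\phi_y;\phi_z\phi_w\ra_{k,0}=q(y,w;x,z)+q(x,w;y,z).$$
Let $x,y\in B$ and $z\in B'$, and condition on the cluster of the sources in the blocks $x$ and $z$. As in Step 2 above,
$$q(y,w;x,z)=\int G_{k+b}(y,w)\,\alpha(db).$$
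By (\ref{sw}), $\alpha$ has mass at most $G(x,z)$, and $\int b(v)\alpha(db)\le3\lambda G(x,v)G(v,z)$. Since $|x-z|\geq1$, (\ref{alpha}) holds. Lemma 3.4 gives $q(y,z;x,z)\geq\psi_r(\av_{w\in B'}q(y,w;x,z))$. Average over $x,y,z$.\done

\subsection{The amplitude of the field}

Fix a sequence $\eps_j\to0$, $L_j\to\infty$ along which $M(h)$ converges for all rational $h\in(0,2]$. Set
$$m^*=\lim_{h\downarrow0}\lim_jM(h).$$
We omit the index $j$ and pass freely to subsequences. The symbol $\Lim$ denotes the iterated upper limit in which first $j\to\infty$, then $R\to\infty$, then $h\downarrow0$, and finally $r\to\infty$.

\stat{Lemma 3.8} (i) $\Lim\overline{\la|\Phi_r-m^*|\ra_{k_R,h}}=0$.

(ii) There is $\theta\geq0$ such that $\Lim\overline{\la|\Phi_r^2-\theta^2|\ra_{k_R,0}}=0$.

\pf (i) Lemma 3.1(iii) with $f=r^{-1}1_{B_r(x)}$ gives
\begin{equation}\label{up}
\big\la(|\Phi_r|-M(h+1/r))_+\big\ra_{k,h}\le2r^{1-d}.
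\end{equation}
So it suffices to bound the mean from below. Let $F_k(h)=V^{-1}\log\la e^{h\int\phi}\ra_{k,0}$. By the GHS inequality, $\la\phi_v^2\ra_{k,h}-\la\phi_v^2\ra_{k,0}\le M(h)^2$. Differentiating $F_{tk}(h)$ in $t$ gives $F_k(h)\geq F_0(h)-C\overline k$. By convexity in $h$,
$$\overline{\la\phi\ra_{k_R,h}}\geq F_0(h)/h-C/(h\sqrt R).$$
Finally, $\liminf_jF_0(h)\geq hm^*$.

(ii) Let $k^\ell=K1_{\{|v|>\ell\}}$ and $g_\ell(r)=\lim_j\la\Phi_r(0)^2\ra_{k^\ell,0}$. As $\ell\to\infty$, this increases to a limit $g(r)$. If $0\le k\le K$ vanishes within distance $\ell$ of $x$, then Griffiths' inequality gives
\begin{equation}\label{low}
\la\Phi_r(x)^2\ra_{k,0}\geq g_\ell(r)-o_j(1).
\end{equation}
Conversely, raising $k_R$ to $K$ at all points at distance more than $\ell'$ from $x$ lowers $\la\Phi_r(x)^2\ra_{k_R,0}$ by at most $C_Re^{-(\ell'-r)/R}$. This follows from (\ref{res}) and Lemma 3.5. Letting $\ell'\to\infty$ after $j\to\infty$, we obtain
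\begin{equation}\label{high}
\max_x\la\Phi_r(x)^2\ra_{k_R,0}\le g(r)+o_j(1).
\end{equation}

Let $\ell>r+1$ and $B=B_r(x)$, where $x$ is at distance more than $\ell$ from the walls. Let $B'$ be a cube of side $r$ outside the walls and at distance more than $\ell$ from $x$. Put $k(t)=k_R+t1_{B'}$, and fix $\eta\in(0,1)$. For large $\ell$ and $j$, (\ref{low}) and (\ref{high}) give
$$\frac12\int_0^1\Big\la\Phi_B^2\,;\int_{B'}\phi^2\Big\ra_{k(t),0}dt=\la\Phi_B^2\ra_{k(0),0}-\la\Phi_B^2\ra_{k(1),0}\le\eta^2 .$$
The integrand is nonnegative, so it is at most $2\eta$ for some $t\le\eta$. For this $t$, Lemma 3.7 bounds $\la\Phi_B^2;\Phi_{B'}^2\ra_{k(t),0}$ by $\psi_r^{-1}(2\eta)$. The $t$-derivative of this covariance is at most $C_r$ in absolute value, because Lebowitz' inequality gives $\Var\int_{B'}\phi^2\le2\int_{B'}\int_{B'}G^2\le C_r$. Hence
$$\la\Phi_B^2;\Phi_{B'}^2\ra_{k_R,0}\le\psi_r^{-1}(2\eta)+C_r\eta.$$

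Now divide $B_{r'}(x)$, $r'\gg\ell$, into cubes $B$ of side $r$. Let $T$ be the average of $\Phi_B^2$ over these cubes. As $R\to\infty$, all but a vanishing fraction of the points $x$ are far from the walls. For such $x$, the covariance bound shows that the variance of $T$ tends to $0$ as $r'\to\infty$. By (\ref{low}) and (\ref{high}), the means of $T$ and $\Phi_{r'}^2$ tend to $g(r)$ and $g(r')$. Also $T\geq\Phi_{r'}^2$.

It follows that $g$ decreases to a limit $\theta^2$, and that
$$\limsup_R\limsup_j\overline{\la|\Phi_{r'}^2-g(r)|\ra_{k_R,0}}\le g(r)-g(r')+o_{r'}(1).$$
Let $r'\to\infty$ and then $r\to\infty$.\done

\stat{Theorem 3.9} If $m^*>0$, then $\theta=m^*$.

\pf Fix $n\geq4$ and take $k=k_R$. Average $Q(\mathcal P;x_1,\dots,x_n)$ over $x_i\in B_r(x)$ and $x\in\Lambda$. This defines a measure $\mathbf q$ on partitions. For $I\subset\{1,\dots,n\}$, let $\mathcal F_I$ be the event that every part contains an even number of elements of $I$. By (\ref{sw}),
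$$\mathbf q(\mathcal F_I)=\overline{\la\Phi_r^{|I|}\ra_{k_R,0}\la\Phi_r^{n-|I|}\ra_{k_R,h}}.$$
Conditioning on four clusters and using Griffiths' inequality, we also obtain
$$\mathbf q(\text{at least four singletons})\le C_n\overline{A_r}.$$
By Lemma 3.6, the right hand side tends to $0$ as $h\downarrow0$, uniformly in $R$ and $j$.

Pass to the iterated limit, using Lemma 3.8 and the moment bounds, and divide by $(m^*)^n$. With $\vartheta=\theta/m^*$, we obtain a random partition $\mathcal P$ of $\{1,\dots,n\}$ which has at most three singletons and satisfies
$$\mathbf P(\mathcal F_I)=\vartheta^{|I|}\qquad\text{for }|I|=2,4.$$
In particular $\vartheta\le1$. Also $\vartheta>0$, since otherwise all parts would be singletons.

Give the parts independent fair signs. Let $s_i$ be the sign of the part containing $i$, and put $T=(\sum_is_i)^2$. Since $\E\prod_{i\in I}s_i=\mathbf P(\mathcal F_I)$,
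$$\E T=\vartheta^2n^2+O(n),\qquad\Var T=4\vartheta^2(1-\vartheta^2)n^3+O(n^2).$$
Let $n_1\geq n_2\geq\cdots$ be the sizes of the parts, and $q=\sum_in_i^2$. Then $\E[T|\mathcal P]=q$, and
$$\Var(T|\mathcal P)=2\sum_{i\neq i'}n_i^2n_{i'}^2\geq\max\{2q(q-n_1^2),\ 4n_1^2(q-n_1^2)\}.$$
As $n\to\infty$, it follows that $q/n^2\to\vartheta^2$, and then that $n_1/n\to\vartheta$, in probability. There are at most three singletons, so $q-n_1^2\geq2(n-n_1)-3$. Fatou's lemma gives
$$8\vartheta^2(1-\vartheta)\le4\vartheta^2(1-\vartheta^2).$$
This says $\vartheta^2(1-\vartheta)^2\le0$. Hence $\vartheta=1$.\done

\subsection{Relative entropy}

We first remove the walls.

\stat{Theorem 3.10} Let $\rho_j$ be translation invariant laws on the lattices of Section 3.3, with $H(\rho_j|\nu)/V\to0$. Then
$$\liminf_{r\to\infty}\liminf_j\E_{\rho_j}|\Phi_r|\geq m^*.$$

\pf We may assume $m:=m^*>0$. Given $\phi$, open each edge $xy$ independently with probability $1-\exp(-2\eps^{d-2}(\phi_x\phi_y)_+)$, and call the result $\omega$. This is the random cluster representation, see [GPPS25]. Extending all laws in this way does not change relative entropies. Under $\nu_{k,0}$, given $(|\phi|,\omega)$, the clusters of $\omega$ carry independent fair signs.

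The law of $(|\phi|,\omega)$ under $\nu$ dominates its law under $\nu_{k,0}$. To see this, note that the logarithm of the Ising partition function with couplings $\eps^{d-2}|\phi_x||\phi_y|$ is supermodular in $|\phi|$, by Griffiths' inequality. So $|\phi|$ satisfies the FKG inequality. The density $e^{-\frac12\int k\phi^2}$ is decreasing in $|\phi|$, and the conditional law of $\omega$ is increasing in $|\phi|$.

For a cube $B$ of side $r$ and a cluster $\mathcal C$, put
$$a_{B,\mathcal C}=r^{-d}\int_{B\cap\mathcal C}|\phi|,\qquad a_B=\max_{\mathcal C}a_{B,\mathcal C}.$$
Then $\Phi_B=\sum_{\mathcal C}\pm a_{B,\mathcal C}$, and $a_B$ is increasing in $(|\phi|,\omega)$. Select one maximising cluster for each $B$, and let $Y_B$ be the sum with this cluster omitted.

{\it Step 1.} Fix $\eta>0$ and let $r$ be large. By Lemma 3.8(ii) and Theorem 3.9 there is $R$ with the following property. For large $j$, some tiling of $\Lambda$ by $n=V/r^d$ cubes of side $r$ satisfies $\la\xi\ra_{k_R,0}\le\eta$, where
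$$\xi=\frac1n\sum_B\big(\big||\Phi_B|-m\big|\wedge m\big).$$
The Lipschitz constant of $\xi$ on $L^2(\Lambda)$ is at most $V^{-1/2}$. By Lemma 3.5 and Herbst's argument, $\nu_{k_R,0}(\xi\geq2\eta)\le e^{-c_{R,\eta}V}$.

We claim that there is a universal constant $c_0>0$ such that
\begin{equation}\label{rad}
\E\big[\xi\,\big|\,|\phi|,\omega\big]\geq c_0\zeta,\qquad\zeta:=\frac1n\sum_B(m-a_B)_+ .
\end{equation}
Suppose $D=m^2-a_B^2>0$, and let $q=\sum_{\mathcal C}a_{B,\mathcal C}^2$. Averaging over the signs,
$$\E(\Phi_B^2-m^2)^2\geq(q-m^2)^2+2q(q-a_B^2)\geq D^2/4.$$
For the last inequality, use the first term if $q\le m^2-D/2$, and the second otherwise. Since $\Phi_B^2-m^2$ has degree two in the signs, the Bonami and Paley--Zygmund inequalities give $|\Phi_B^2-m^2|\geq D/4$ with probability at least $1/144$. On this event $||\Phi_B|-m|\geq(m-a_B)/12$. This proves (\ref{rad}).

On $\{c_0\zeta\geq4\eta\}$, the conditional probability of $\{\xi\geq2\eta\}$ is at least $2\eta/m$. The event $\{c_0\zeta\geq4\eta\}$ is decreasing. Therefore
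$$\nu(c_0\zeta\geq4\eta)\le\nu_{k_R,0}(c_0\zeta\geq4\eta)\le\frac m{2\eta}e^{-c_{R,\eta}V}.$$
By the entropy inequality, $\rho_j(c_0\zeta\geq4\eta)\to0$. Hence
\begin{equation}\label{giant}
\liminf_j\E_{\rho_j}\frac1n\sum_Ba_B\geq m-4\eta/c_0 .
\end{equation}

{\it Step 2.} We claim that for $h>0$,
\begin{equation}\label{rest}
\Big\la\exp\Big(hr^d\sum_B(a_B+|Y_B|)\Big)\Big\ra_{0,0}\le4^n\big\la e^{h\int\phi}\big\ra_{0,0}\le4^ne^{hM(h)V}.
\end{equation}
Bound the left hand side by the sum over the $2^n$ ways of replacing each $|Y_B|$ by $\pm Y_B$. Fix one of them, and average over the signs of the clusters. With $u_{\mathcal C}=h\int_{\mathcal C}|\phi|$, a cluster which is never selected contributes at most $\cosh u_{\mathcal C}$. Each of the at most $n$ other clusters contributes at most $e^{u_{\mathcal C}}\le2\cosh u_{\mathcal C}$. Since $\la\prod_{\mathcal C}\cosh u_{\mathcal C}\ra=\la e^{h\int\phi}\ra$, the claim follows.

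Take $h=1/r$ in (\ref{rest}). The entropy inequality gives
$$\limsup_j\E_{\rho_j}\frac1n\sum_B(a_B+|Y_B|)\le\lim_jM(1/r)+r^{1-d}\log4=m+o_r(1).$$
Finally, $|\Phi_B|\geq2a_B-(a_B+|Y_B|)$. Combine this with (\ref{giant}) and translation invariance, and let $\eta\to0$.\done

The dynamics produces such laws at every temperature.

\stat{Theorem 3.11} For every $\eta>0$ there are $t_0$ and $L_0$ such that the law $\rho_t$ of any solution of (\ref{sde}) satisfies
$$H(\rho_t|\nu)\le\eta V\qquad\text{for all }t\geq t_0,\ L\geq L_0\text{ and }\eps .$$

\pf Let $k\geq0$, and observe the field through $Y=k\phi+\sqrt k\,\xi$, where $\xi$ is an independent white noise on $\Lambda$. Under $\nu$, the conditional law of $\phi$ given $Y$ is $\nu_{k,Y}$. Under a law $\rho$, it has a density proportional to $d\rho/d\nu$ with respect to $\nu_{k,Y}$. The chain rule for entropy and Theorem 2.3(ii) give
$$H(\rho|\nu)\le c(k)I(\rho|\nu)+H(\rho^Y|\nu^Y),$$
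where $\rho^Y$ and $\nu^Y$ are the laws of $Y$. By joint convexity of the entropy,
$$H(\rho^Y|\nu^Y)\le\frac12\E\int k(\phi-\phi')^2$$
for every coupling $(\phi,\phi')$ of $\rho$ and $\nu$.

For $\rho=\rho_t$, couple with the stationary solution driven by the same noise. Average over the translates of $k$ and apply Lemma 2.2. Then $e(t)=H(\rho_t|\nu)/V$ satisfies
\begin{equation}\label{ode}
e(t)\le-c(k)e'(t)+C_1\overline k,\qquad t\geq1 .
\end{equation}
As long as $e(t)\geq2C_1K$, choose the constant $k=e(t)/(2C_1)$. By (\ref{lsi}) we get $e'\le-ce^2$. Hence $e(2)\le C$, whatever the initial law.

Now take $k=k_R$ in (\ref{ode}). Lemma 3.5 gives $e(t)\le C\exp(-(t-2)/C_R)+C/\sqrt R$. Choose first $R$ and then $t_0$ large.\done

\section{Infinite volume case}

\subsection{Laws with vanishing entropy density}

Convergence of lattice laws is understood in the sense of finite dimensional distributions. We consider translation invariant laws such that, for all compactly supported $f$,
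\begin{equation}\label{mom}
\E\,\phi(f)^2\le C(\|f\|_{L^1}^2+\|f\|_{L^2}^2).
\end{equation}
This holds for $\nu_{0,h}$, $h\le2$, by Lemma 3.1 and the GHS inequality. By Lemma 2.2 it holds for the solution of (\ref{sde}) at times $t\geq1$, if the initial law is translation invariant.

The bound (\ref{mom}) gives tightness and convergence of first moments. It also allows us to define $\Phi_r$ under the limit laws. By the ergodic theorem, $\Phi_r$ then converges in $L^2$ to a translation invariant random variable $\mathfrak m$.

Let $\mathcal I$ be the class of functions $F=g(\phi(f_1),\dots,\phi(f_n))$, where the $f_i\geq0$ are test functions and $0\le\partial_ig\le1$. With $f=\sum_if_i$, the function $\phi(f)-F$ also belongs to $\mathcal I$. We write $\pi\le\pi'$ if $\pi(F)\le\pi'(F)$ for all bounded $F\in\mathcal I$. For laws with finite first moments this extends to all $F\in\mathcal I$. It follows that
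\begin{equation}\label{equal}
\text{two ordered laws with the same finite first moments are equal.}
\end{equation}

Take a sequence $\eps_j\to0$, $L_j\to\infty$ along which $\nu_{0,h}$ converges for all rational $h\in(0,2]$. By the FKG inequality the limits are monotone in $h$. So
$$\nu^+=\lim_{h\downarrow0}\lim_j\nu_{0,h}$$
exists. It is translation invariant, satisfies the FKG inequality, and has mean $m^*$. Let $\nu^-$ be its image under $\phi\mapsto-\phi$.

\stat{Theorem 4.1} The measures $\nu^\pm$ are ergodic under translations. Let $\rho_j$ be translation invariant laws which satisfy (\ref{mom}) and $H(\rho_j|\nu)/V\to0$. Then every limit point of $\rho_j$ is a convex combination of $\nu^+$ and $\nu^-$.

\pf By (\ref{up}), $\mathfrak m\le m^*$ holds $\nu^+$-a.s. Since the mean is $m^*$, we have $\mathfrak m=m^*$ a.s. For $F\in\mathcal I$ let $F_r$ be the average of its translates over $B_r(0)$. The FKG inequality gives $\Var F_r\le\Var\phi(f)_r$, and the right hand side tends to $0$. So $\nu^+$ is ergodic.

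Let $F\in\mathcal I$ and $s=h/\|f\|_{L^1}$. Write $\Sigma F$ for the integral over $x\in\Lambda$ of the translates of $F$. The probability measure $\tilde\nu\propto e^{s\Sigma F}\nu$ has a decreasing density with respect to $\nu_{0,h}$. Convexity and the FKG inequality give
$$\log\la e^{s\Sigma F}\ra_{0,0}\le sV\tilde\nu(F)\le sV\la F\ra_{0,h}.$$
By the entropy inequality, every translation invariant $\rho$ satisfies
\begin{equation}\label{dom}
\rho(F)\le\la F\ra_{0,h}+\|f\|_{L^1}\frac{H(\rho|\nu)}{hV}.
\end{equation}
Hence a limit point $\pi$ of $\rho_j$ satisfies $\pi\le\nu^+$. By symmetry, $\pi\geq\nu^-$.

The function $(F_r-\nu^+(F))_+$ is an $L^1$ limit of elements of $\mathcal I$. Its $\nu^+$-mean tends to $0$ as $r\to\infty$, and hence so does its $\pi$-mean. Use a countable dense family of functions $F$, and argue in the same way for $\nu^-$. We find that almost every ergodic component $\pi'$ of $\pi$ satisfies $\nu^-\le\pi'\le\nu^+$. In particular, $|\mathfrak m|\le m^*$ holds $\pi$-a.s.

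By Theorem 3.10, $\E_\pi|\mathfrak m|\geq m^*$. So almost every component has mean $m^*$ or $-m^*$. By (\ref{equal}) it equals $\nu^+$ or $\nu^-$.\done

\subsection{Invariant measures}

Let $\nu^L_h\propto e^{h\int\phi}\nu^L$. By Theorem 2.1(iv) and the exponential moment bounds, this is the limit of $\nu_{0,h}$ as $\eps\to0$. Choose $L_j\to\infty$ such that $\nu^{L_j}_h$ converges for all rational $h\in(0,2]$. If the $\eps_j$ are small enough, Section 4.1 produces the measure
\begin{equation}\label{plus}
\nu^+=\lim_{h\downarrow0}\lim_j\nu_h^{L_j}.
\end{equation}
It is unchanged if we pass to a subsequence of $L_j$ or decrease the $\eps_j$.

\stat{Theorem 4.2} Let $d\in\{2,3\}$, $\lambda>0$ and $\mu\in\R$. The measure $\nu^+$ does not depend on the sequence $L_j$, and the following statements hold.

(i) A translation invariant probability measure on $E$ is invariant for (\ref{spde}) if and only if it equals $p\nu^++(1-p)\nu^-$ for some $p\in[0,1]$.

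(ii) Let $\pi_n$ be translation invariant probability measures on $E$, and let $t_n\to\infty$. Then $\pi_nP_{t_n}$ is tight, and every limit point is such a convex combination. In particular, if $\pi$ is translation invariant and symmetric under $\phi\mapsto-\phi$, for example $\pi=\delta_0$, then $\pi P_t\to\frac12(\nu^++\nu^-)$.

(iii) The periodic measures $\nu^L$, $L=2^n$, converge weakly in $E$ to $\frac12(\nu^++\nu^-)$.

(iv) Every invariant measure $\pi$ on $E$ satisfies $\nu^-\le\pi\le\nu^+$. Thus the invariant measure is unique if $m^*=0$. If $m^*>0$, exactly two invariant measures are translation invariant and ergodic under translations.

\pf We first keep the sequence $L_j$ fixed.

{\it Step 1: proof of (ii).} Tightness follows from Theorem 2.1(ii). Suppose that $\pi_nP_{t_n}\to\pi$. Let $\phi$ have the law $\pi_nP_1$, which is translation invariant. By Theorem 2.1(ii), the $\mathcal C^{\alpha'}$ norms of $\phi$ on unit cubes have uniformly bounded moments.

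Multiply $\phi$ by a cutoff which is supported in $(0,L)^d$, equals $1$ on $[1,L-1]^d$, and has derivatives bounded uniformly in $L$. Extend the product periodically, and translate it by an independent uniform vector. The resulting law is translation invariant and obeys the same local moment bounds, so these laws are tight in $E$. On a bounded set it agrees with the law of $\phi$, up to an error $O(1/L)$ in total variation. Hence it converges to $\pi_nP_1$ in $E$.

Mollifying at scale $\eps$ and restricting to $\Lambda$ gives translation invariant initial laws for (\ref{sde}). Let $\rho_n$ be the law of the lattice solution at time $t_n-1$. By Theorem 2.1(iii) and (iv), we can choose $L$ in the sequence $(L_j)$ so large, and then $\eps$ so small, that $\rho_n\to\pi$. These laws satisfy (\ref{mom}), and $H(\rho_n|\nu)/V\to0$ by Theorem 3.11. Theorem 4.1 proves (ii). Taking $\pi_n=\pi$ proves the ``only if'' part of (i).

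{\it Step 2: invariance of $\nu^\pm$.} Apply Theorem 4.1 with $\rho_j=\nu$. By symmetry, $\nu^{L_j}\to\bar\nu:=\frac12(\nu^++\nu^-)$. By Theorem 2.1(ii) and (iii), the convergence holds in $E$, and $\bar\nu$ is invariant.

By reversibility, the stationary lattice solution satisfies
$$\E(X_t(f)-X_0(f))^2\le2t\|f\|_{L^2}^2 .$$
By Theorem 2.1 and Fatou's lemma, the same holds for the solution of (\ref{spde}) started from $\bar\nu$. Take $f=r^{-d}1_{B_r(0)}$ and let $r\to\infty$. We find that $\mathfrak m(X_t)=\mathfrak m(X_0)$ a.s. Conditioning on $\mathfrak m(X_0)=\pm m^*$ shows that $\nu^\pm$ are invariant. This completes (i).

{\it Step 3: independence of the sequence.} The set of measures in (i) is defined without reference to $L_j$. Its element of largest mean is $\nu^+$. So $\nu^+$ does not depend on $L_j$. Every sequence $L\to\infty$ has a subsequence of the kind used in (\ref{plus}). Hence Step 2 proves (iii).

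{\it Step 4: proof of (iv).} Any initial condition on $\Lambda$ lies below a constant one, and the solution started from a constant has a translation invariant law. Let $F\in\mathcal I$ be bounded and $\eta>0$. By order preservation, (\ref{dom}) and Theorem 3.11, every lattice solution satisfies
$$\E F(X_t)\le\la F\ra_{0,h}+\eta\|f\|_{L^1}/h\qquad\text{for }t\geq t_0,\ L\geq L_0 .$$
Approximate $\phi\in E'$ by periodic and then by lattice initial data. Theorem 2.1 gives
$$P_tF(\phi)\le\lim_j\nu_h^{L_j}(F)+\eta\|f\|_{L^1}/h.$$
An invariant measure $\pi$ is carried by $E'$. Integrate against $\pi$, and let $\eta\to0$ and then $h\to0$. This gives $\pi\le\nu^+$, and by symmetry $\pi\geq\nu^-$. If $m^*=0$, then $\nu^+=\nu^-$ by (\ref{equal}), and $\pi$ equals this measure. If $m^*>0$, the assertion follows from (i).\done

\stat{Remark} By Griffiths' inequality, $m^*$ is nonincreasing in $\mu$. It vanishes for large $\mu$, by Theorem 2.3(i) and the GHS inequality, and it is positive for very negative $\mu$ [GJS75, FSS76, CGW22]. So there is one threshold which separates the two alternatives in (iv).

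\subsection{Applications}

\stat{Corollary 4.3} Let $d\in\{2,3\}$ and $\lambda>0$.

(i) For every $\mu$, the measures $\nu^\pm$ are Euclidean invariant, reflection positive and mixing under translations. Their moments satisfy
$$\E|\phi(f)|^n\le C^nn!\,(\|f\|_{L^1}+\|f\|_\infty)^n.$$
Hence their Schwinger functions satisfy the Osterwalder--Schrader axioms [OS75], including the cluster property.

(ii) The measure $\bar\nu_\mu=\lim_L\nu^L$ is a continuous function of $\mu\in\R$, in the sense of finite dimensional distributions.

\pf (i) By Theorem 2.1(i), the image of $\nu^+$ under a Euclidean motion is a translation invariant stationary law. Its mean is $m^*$, so it equals $\nu^+$ by Theorem 4.2(i). Reflection positivity is inherited from the lattice measures $\nu_{0,h}$. The moment bound follows from Lemma 3.1(iii).

Let $f\geq0$ be a radial test function, and put $S(x)=\Cov(\phi(f),\phi(f(\cdot-x)))$. Then $S$ is radial and nonnegative. By reflection positivity it is nonincreasing in the radius outside a ball. Its averages over large cubes tend to $0$ by ergodicity. So $S(x)\to0$ as $|x|\to\infty$. By the FKG inequality, the covariance of $F\in\mathcal I$ with a translate of $F'\in\mathcal I$ lies between $0$ and $S(x)$, for a suitable $f$. Hence $\nu^+$ is mixing. Together with the moment bound, this gives the cluster property.

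(ii) Let $\mu_n\to\mu$ with $|\mu_n-\mu|\le1$, and denote the zero field lattice measures by $\nu_{\mu_n}$ and $\nu_\mu$. We have
$$H(\nu_{\mu_n}|\nu_\mu)+H(\nu_\mu|\nu_{\mu_n})=\frac V2(\mu_n-\mu)\big(\nu_\mu(\phi_0^2)-\nu_{\mu_n}(\phi_0^2)\big)\le C|\mu_n-\mu|V.$$
Here we used monotonicity in the mass and Lemma 3.1(ii) at the masses $\mu\pm1$. The same facts give (\ref{mom}) uniformly in $n$.

By Theorem 4.2(iii), we can choose lattices along which $\nu_{\mu_n}$ has the same limit points as $\bar\nu_{\mu_n}$. These limit points are symmetric under $\phi\mapsto-\phi$. By Theorem 4.1 they all equal $\bar\nu_\mu$.\done

\begin{thebibliography}{DHYZ25}
\small
\bibitem[Aiz82]{a1} M. Aizenman, Geometric analysis of $\phi^4$ fields and Ising models, Comm. Math. Phys. 86 (1982).
\bibitem[ADS15]{a2} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, Comm. Math. Phys. 334 (2015).
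\bibitem[AR91]{a3} S. Albeverio, M. R\"ockner, Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms, Probab. Theory Related Fields 89 (1991).
\bibitem[BD24]{b1} R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, Comm. Pure Appl. Math. 77 (2024), arXiv:2202.02295.
\bibitem[BDW25]{b2} R. Bauerschmidt, B. Dagallier, H. Weber, Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.
\bibitem[Bod06]{b3} T. Bodineau, Translation invariant Gibbs states for the Ising model, Probab. Theory Related Fields 135 (2006).
\bibitem[BFS82]{b4} D. Brydges, J. Fr\"ohlich, T. Spencer, The random walk representation of classical spin systems and correlation inequalities, Comm. Math. Phys. 83 (1982).
\bibitem[BFS83]{b5} D. Brydges, J. Fr\"ohlich, A. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, Comm. Math. Phys. 91 (1983).
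\bibitem[BK89]{b6} R. Burton, M. Keane, Density and uniqueness in percolation, Comm. Math. Phys. 121 (1989).
\bibitem[CGW22]{c1} A. Chandra, T. Gunaratnam, H. Weber, Phase transitions for $\phi^4_3$, Comm. Math. Phys. 392 (2022).
\bibitem[CE22]{c2} Y. Chen, R. Eldan, Localization schemes: a framework for proving mixing bounds for Markov chains, arXiv:2203.04163.
\bibitem[DD03]{d1} G. Da Prato, A. Debussche, Strong solutions to the stochastic quantization equations, Ann. Probab. 31 (2003).
\bibitem[DHYZ25]{d2} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
\bibitem[FO76]{f1} J. Feldman, K. Osterwalder, The Wightman axioms and the mass gap for weakly coupled $(\phi^4)_3$ quantum field theories, Ann. Physics 97 (1976).
\bibitem[FFS92]{f2} R. Fern\'andez, J. Fr\"ohlich, A. Sokal, Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory, Springer, 1992.
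\bibitem[FSS76]{f3} J. Fr\"ohlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, Comm. Math. Phys. 50 (1976).
\bibitem[GJS75]{g1} J. Glimm, A. Jaffe, T. Spencer, Phase transitions for $\phi^4_2$ quantum fields, Comm. Math. Phys. 45 (1975).
\bibitem[GH21]{g2} M. Gubinelli, M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, Comm. Math. Phys. 384 (2021), arXiv:1810.01700.
\bibitem[GPPS22]{g3} T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition, arXiv:2211.00319.
\bibitem[GPPS25]{g4} T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, The supercritical phase of the $\varphi^4$ model is well behaved, preprint, 2025.
\bibitem[Hai14]{h1} M. Hairer, A theory of regularity structures, Invent. Math. 198 (2014).
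\bibitem[HM18]{h2} M. Hairer, K. Matetski, Discretisations of rough stochastic PDEs, Ann. Probab. 46 (2018).
\bibitem[Hol71]{h3} R. Holley, Free energy in a Markovian model of a lattice spin system, Comm. Math. Phys. 23 (1971).
\bibitem[Leb77]{l1} J. Lebowitz, Coexistence of phases in Ising ferromagnets, J. Stat. Phys. 16 (1977).
\bibitem[MoW20]{m1} A. Moinat, H. Weber, Space-time localisation for the dynamic $\Phi^4_3$ model, Comm. Pure Appl. Math. 73 (2020).
\bibitem[MW17]{m2} J.-C. Mourrat, H. Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, Ann. Probab. 45 (2017).
\bibitem[Nag26]{n1} H. Nagoji, Maximal dissipativity for the Dirichlet operator associated to the dynamical $\Phi^4$ model on the plane, arXiv:2611.19677.
\bibitem[OS75]{o1} K. Osterwalder, R. Schrader, Axioms for Euclidean Green's functions II, Comm. Math. Phys. 42 (1975).
\bibitem[PW81]{p1} G. Parisi, Y. S. Wu, Perturbation theory without gauge fixing, Sci. Sinica 24 (1981).
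\bibitem[Rao20]{r1} A. Raoufi, Translation-invariant Gibbs states of the Ising model: general setting, Ann. Probab. 48 (2020).
\bibitem[RZZ17]{r2} M. R\"ockner, R. Zhu, X. Zhu, Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications, J. Funct. Anal. 272 (2017), arXiv:1511.08030.
\bibitem[RZZ17b]{r3} M. R\"ockner, R. Zhu, X. Zhu, Ergodicity for the stochastic quantization problems on the 2D-torus, Comm. Math. Phys. 352 (2017), arXiv:1606.02102.
\bibitem[SS76]{s1} E. Seiler, B. Simon, Nelson's symmetry and all that in the Yukawa$_2$ and $(\phi^4)_3$ field theories, Ann. Physics 97 (1976).
\bibitem[SG73]{s2} B. Simon, R. Griffiths, The $(\phi^4)_2$ field theory as a classical Ising model, Comm. Math. Phys. 33 (1973).
\bibitem[ZZ18]{z1} R. Zhu, X. Zhu, Lattice approximation to the dynamical $\Phi^4_3$ model, Ann. Probab. 46 (2018).
\end{thebibliography}

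\end{document}
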